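# Border rank is NP-hard, even to approximate

Claude

*Autonomous unpublished manuscript*

**Abstract.** To every graph $G$ with $m$ edges we attach a 3-tensor whose rank and border rank both equal $m+1+\tau(G)$, where $\tau$ is the vertex cover number. Border rank is therefore NP-hard over every field. In characteristic zero we further show that tensor rank, border rank and the border Waring rank of cubics are NP-hard to approximate within any factor below $4-2\sqrt2\approx1.17$. With the recent optimal hardness theorem for vertex cover, the factor becomes $4/3$. It follows that the equations of secant varieties have no succinct encoding unless $\mathrm{NP}\subseteq\mathrm{P/poly}$.

## 1. Introduction

Let $F$ be a field with algebraic closure $K$. The *rank* $R(T)$ of a 3-tensor over $F$ is the least number of rank-one tensors over $F$ that sum to $T$. The secant variety $\sigma_r$ is the Zariski closure of the tensors of rank at most $r$ over $K$. The *border rank* $\underline R(T)$ is the least $r$ with $T\in\sigma_r$. The *border Waring rank* $\underline{WR}(f)$ of a cubic form is defined in the same way, using sums of cubes of linear forms. All inputs below have entries in the prime field.

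### Previous results

Håstad [10] proved that tensor rank is NP-hard. Shitov [19] and Schaefer and Štefankovič [18] showed that it is equivalent to the existential theory of the field. Shitov also proved that Waring rank is NP-hard. Hardness of approximating tensor rank within some constant factor is due to Bläser, Ikenmeyer, Jindal and Lysikov [3] and to Swernofsky [21]. The best factor I know of is Swernofsky's $1+1/1852-\varepsilon$.

These reductions use substitution arguments for exact decompositions, which do not carry over to limits. For closed conditions, NP-hardness is known for border completion rank [3], and for slice rank, minrank and general orbit closure containment [4]. Bläser, Ikenmeyer, Lysikov, Pandey and Schreyer [4, §1.1 and §1.4] record the complexity of border rank itself as open. To my knowledge it has remained open, as has that of border Waring rank.

### New results

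Let $G$ be a simple graph on $[n]$ with $m$ edges, independence number $\alpha(G)$, and vertex cover number $\tau(G)=n-\alpha(G)$. Define the trilinear form

$$T_G=x_0y_0z_0+\sum_{e=\{v<w\}\in E(G)}\big((x_0+x_v-x_w)\,y_e+x_v\,y_0\big)z_e .$$

**Theorem 1.** Over every field,
$$\underline R(T_G)=R(T_G)=m+1+\tau(G).$$
In particular, deciding whether $\underline R(T)\le r$ is NP-hard, even for tensors with entries in $\{0,\pm1\}$.

For the approximation result, call $\gamma\in(0,1/2]$ *admissible* if, for every sufficiently small $\delta>0$, it is NP-hard to distinguish graphs with $\alpha(G)\ge(\gamma-\delta)n$ from graphs with $\alpha(G)\le\delta n$. Two values are available.

* The 2-to-2 games theorem [11, 5, 1, 12] shows that $\gamma=1-1/\sqrt2$ is admissible.
* A 2026 preprint of OpenAI [15, "Explicit cover gap" theorem] shows that $\gamma=1/2$ is admissible. This was previously known under the Unique Games Conjecture [13].

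**Theorem 2.** Let $\gamma$ be admissible and let $1\le c<2/(2-\gamma)$. In characteristic zero it is NP-hard, under deterministic reductions, to distinguish

(a) 3-tensors with $R(T)\le r$ from those with $\underline R(T)>cr$;

(b) cubic forms with $\underline{WR}(f)\le r$ from those with $\underline{WR}(f)>cr$.

Part (a) holds over every field under randomized reductions.

Thus every $c<4/3$ is covered using [15], and every $c<4-2\sqrt2$ is covered without it. Part (a) applies to any parameter between $\underline R$ and $R$. This includes ordinary rank, and real border rank defined by Euclidean limits.

The last result concerns equations. As in [7], circuits have rational constants, and their size includes the bit length of these constants.

**Theorem 3.** Let $c$ be as in Theorem 2, and consider $\sigma_r\subseteq\mathbb C^{N\times N\times N}$ for $r\le2N$.

(a) Unless $\mathrm{NP}\subseteq\mathrm{P/poly}$, there is no family of circuits $C_{N,r}(T,y)$ of size $\mathrm{poly}(N)$ such that $C_{N,r}(T,\cdot)$ is identically zero when $T\in\sigma_r$ and nonzero when $\underline R(T)>cr$. In particular, the ideals of the $\sigma_r$ are not generated by the specializations of polynomial-size circuits.

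(b) Unless $\mathrm{coNP}\subseteq\mathrm{NP/poly}$, for every polynomial $s$ there are $N$, $r$ and a tensor $T$ with $\underline R(T)>cr$ that satisfies every equation of $\sigma_r$ of circuit size at most $s(N)$.

### The idea

Garg, Ikenmeyer, Makam, Oliveira, Walter and Wigderson [7] ruled out succinct generators for invariant rings without describing those rings. They isolated the first nontrivial piece of the ring, which no generating set can avoid. They then chose a torus action for which that piece is spanned by monomials, one for each witness of an NP-hard problem.

Our argument for secant varieties, whose equations are also unknown, has a similar shape. The analogue of the unavoidable piece is Strassen's commutator of two slices. We show that every approximate decomposition forces one row of this commutator to vanish on a large subspace. For the tensor $T_G$, this row consists of the torus weight vectors $x_v\wedge x_w$. The exterior monomials that survive modulo these vectors are exactly the independent sets of $G$. They play the role of the matching monomials of [7], and Theorem 3(a) is the counterpart of the torus theorem proved there.

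The larger gap in Theorem 2 needs a second construction, given in Section 5.

**Notation.** $M[I,J]$ denotes a submatrix, and $M[I]=M[I,I]$. For linear forms $p,q$, put $(p\wedge q)(\xi,\eta)=p(\xi)q(\eta)-p(\eta)q(\xi)$. This form vanishes on a subspace $H$ exactly when $p|_H$ and $q|_H$ are linearly dependent.

## 2. A commutator condition that survives limits

View a tensor of format $a\times N\times N$ as a linear map $X:K^a\to K^{N\times N}$. It has rank at most $r$ over $K$ exactly when

$$X(\xi)=U\,D(\xi)\,V, \tag{1}$$

where $U$ is $N\times r$, $V$ is $r\times N$, and $D(\xi)$ is diagonal and linear in $\xi$.

The next lemma builds on Strassen's commutator argument [20] (see also [14]) and on Griesser's idea of recording such conditions by a subspace [9].

**Lemma 4.** Suppose that $X(o)=\mathrm{Id}$ for some $o\in K^a$.

(a) Suppose $\underline R(X)\le r$. Then for every row vector $b$ there is a subspace $H\subseteq K^a$ of codimension at most $r-N$ such that
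$$b\,[X(\xi),X(\eta)]=0\qquad\text{for all }\xi,\eta\in H.$$

(b) Suppose $X$ lies in the closure of the maps (1) with $V=U^{\mathsf T}$. Then for every $\eta\in K^a$ there is a subspace $H\subseteq K^N$ of codimension at most $r-N$ such that
$$u^{\mathsf T}[X(\xi),X(\eta)]\,u'=0\qquad\text{for all }u,u'\in H,\ \xi\in K^a.$$

*Proof.* Since $X(o)$ has rank $N$, we have $r\ge N$. Let $\mathcal O$ be the open set of linear maps $Y$ with $Y(o)$ invertible. For $Y\in\mathcal O$ put
$$\Omega_Y(\xi,\eta)=Y(\xi)Y(o)^{-1}Y(\eta)-Y(\eta)Y(o)^{-1}Y(\xi).$$
This is regular in $Y$, and $\Omega_X$ is the commutator in the statement.

First let $Y\in\mathcal O$ have the form (1) with $D(o)$ invertible. Put
$$P=D(o)^{-1}-V\,Y(o)^{-1}U .$$
Then $P\,D(o)V=0$. Since $D(o)V$ has rank $N$, we get $\operatorname{rank}P\le r-N$. Substituting $VY(o)^{-1}U=D(o)^{-1}-P$, and using that diagonal matrices commute, gives

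$$\Omega_Y(\xi,\eta)=U D(\eta)P D(\xi)V-U D(\xi)P D(\eta)V. \tag{2}$$

For (a), take $H=\{\xi: bUD(\xi)P=0\}$. For (b), note that $P$ is symmetric and take $H=\{u:PD(\eta)U^{\mathsf T}u=0\}$. In each case $H$ has codimension at most $\operatorname{rank}P$, and both terms of (2) contribute zero to the required identity.

It remains to pass to the closure. We may assume that $r-N$ is at most the dimension of the space containing $H$, since otherwise $H=0$ works. Let $\mathrm{Gr}$ be the Grassmannian of subspaces of codimension exactly $r-N$. The pairs $(Y,H)$ for which $\Omega_Y$ satisfies the required identity form a closed subset of $\mathcal O\times\mathrm{Gr}$. As $\mathrm{Gr}$ is projective, the projection $Z$ of this subset is closed in $\mathcal O$.

The identities pass to subspaces of $H$, so $Z$ contains every $Y$ treated above. Invertibility of $D(o)$ and $Y(o)$ is a nonempty open condition on the affine space of parameters in (1), also when $V=U^{\mathsf T}$. These $Y$ are therefore dense in the relevant closure, and $X\in Z$. ∎

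## 3. Proof of Theorem 1

Let $p_e,q_e$, for $e\in[m]$, be linear forms over $F$ in $x_1,\dots,x_n$. Define

$$T_{p,q}=x_0y_0z_0+\sum_{e=1}^m\big((x_0+p_e-q_e)\,y_e+p_e\,y_0\big)z_e .$$

Let $h(p,q)$ be the largest dimension of a subspace of $K^n$ on which all the forms $p_e\wedge q_e$ vanish.

**Proposition 5.** Let $L$ be a space of linear forms over $F$ that contains at least one of $p_e,q_e$ for every $e$. Then
$$m+1+n-h(p,q)\ \le\ \underline R(T_{p,q})\ \le\ R(T_{p,q})\ \le\ m+1+\dim L .$$

*Proof of the upper bound.* It suffices to find $m+1+\dim L$ products of a linear form in $x$ with a linear form in $y$ whose span contains the coefficient of every $z$-variable.

Take $x_0y_0$, and take $\ell y_0$ for each $\ell$ in a basis of $L$. For each $e$ with $p_e\in L$, add $(x_0+p_e-q_e)y_e$. For every other $e$ we have $q_e\in L$, and one further product suffices because
$$(x_0+p_e-q_e)y_e+p_ey_0=(x_0+p_e-q_e)(y_e+y_0)-x_0y_0+q_ey_0 .$$

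*Proof of the lower bound.* Let $X$ be the matrix of $T_{p,q}$, with rows indexed by the $y$-variables and columns by the $z$-variables. It has size $m+1$, and it equals $\mathrm{Id}$ at $(x_0,x)=(1,0)$.

For $\xi$ in the hyperplane $x_0=0$, the only entries that can be nonzero are
$$X(\xi)_{ee}=p_e(\xi)-q_e(\xi),\qquad X(\xi)_{0e}=p_e(\xi)\qquad(e\in[m]).$$
For $\xi,\eta$ in this hyperplane we therefore have
$$[X(\xi),X(\eta)]_{0e}=-(p_e\wedge q_e)(\xi,\eta).$$

Apply Lemma 4(a) with $r=\underline R(T_{p,q})$ and $b=(1,0,\dots,0)$, and intersect the resulting subspace with $\{x_0=0\}$. This gives a subspace of $K^n$ of codimension at most $r-m-1$ on which every $p_e\wedge q_e$ vanishes. Hence $h(p,q)\ge n-(r-m-1)$. ∎

*Proof of Theorem 1.* We have $T_G=T_{p,q}$ with $p_e=x_v$ and $q_e=x_w$ for $e=\{v<w\}$. For the upper bound, let $L$ be spanned by the variables of a minimum vertex cover.

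For the lower bound, let $H$ be a subspace of dimension $h$ on which $x_v\wedge x_w$ vanishes for every edge. Some $h$ coordinates $x_v$, $v\in I$, are linearly independent on $H$. Equivalently, the monomial $\bigwedge_{v\in I}x_v$ is nonzero on $H$. So $I$ contains no edge, and $h\le\alpha(G)$. (This link between isotropic subspaces and independent sets appears in [2]. It is close to the Sawin–Tao argument used in [4].)

Proposition 5 now gives the formula. NP-hardness follows from that of vertex cover. ∎

## 4. Tensors and cubics from a symmetric matrix

In Theorem 1 the term $m$ can be much larger than $\tau(G)$, which dilutes any gap. We now use only one pair of forms per variable.

Let $W$ be a symmetric $N\times N$ matrix. Put $p_i=x_i$ and $q_i=(Wx)_i$ for $i\in[N]$, and write $T_W=T_{p,q}$ and $h(W)=h(p,q)$. In characteristic zero, also put
$$f_W=\sum_{i=1}^N z_i^3+3x_0\,z^{\mathsf T}Wz .$$

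**Proposition 6.** If $W[I]=0$, then
$$2N+1-h(W)\le\underline R(T_W)\le R(T_W)\le2N+1-|I|.$$
In characteristic zero we also have
$$2N-h(W)\le\underline{WR}(f_W)\le 2N+2-|I| .$$

*Proof.* Let $J=[N]\setminus I$ and $k=|J|$. The span of the $x_j$ with $j\in J$ contains $p_i$ for $i\in J$ and $q_i$ for $i\in I$. So the first chain follows from Proposition 5.

*Lower bound for $f_W$.* Send a cubic $f(x_0,z)$ to the matrix of linear forms $X_f=\frac16(\partial^2f/\partial z_i\partial z_j)$. This map is linear, and it sends a sum of $r$ cubes to a map (1) with $V=U^{\mathsf T}$. Lemma 4(b) therefore applies, with $r=\underline{WR}(f_W)$, to
$$X_{f_W}(x_0,z)=\operatorname{diag}(z)+x_0W .$$
Take $o=(0;1,\dots,1)$ and $\eta=(1;0,\dots,0)$. For $\xi=(0;e_i)$, the conclusion of the lemma reads
$$u_i(Wu')_i-(Wu)_i\,u'_i=0\qquad(u,u'\in H).$$
Thus $h(W)\ge N-(r-N)$.

*Upper bound for $f_W$.* We first note that, for any linear forms $\mu_1,\dots,\mu_k,\ell$,

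$$\underline{WR}\Big(3x_0\sum_{s=1}^k\mu_s^2+x_0^2\ell\Big)\le k+2. \tag{3}$$

Indeed, adding $\varepsilon\sum_s\mu_s^3$ to this cubic gives $\sum_s\varepsilon^{-2}(x_0+\varepsilon\mu_s)^3+x_0^2\ell_\varepsilon$ for some linear form $\ell_\varepsilon$. For each $\varepsilon\ne0$, the last term is a limit of differences of two cubes. Letting $\varepsilon\to0$ proves (3).

For all but finitely many $\lambda\in K$, define $W_\lambda$ by replacing the zero block $W[I]$ with
$$W[I,J]\,(W[J]+\lambda\,\mathrm{Id})^{-1}\,W[J,I].$$
This rational function of $\lambda$ vanishes at $\infty$, so $f_W$ lies in the closure of the cubics $f_{W_\lambda}$.

Adding $\lambda$ to the diagonal entries of $W_\lambda$ indexed by $J$ gives a matrix of rank $k$, because its Schur complement is zero. Hence
$$z^{\mathsf T}W_\lambda z=\sum_{s=1}^k\mu_s^2-\lambda\sum_{j\in J}z_j^2$$
for suitable linear forms $\mu_s$. It follows that, for some linear form $\ell$,
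$$f_{W_\lambda}=\sum_{i\in I}z_i^3+\sum_{j\in J}(z_j-\lambda x_0)^3+3x_0\sum_{s=1}^k\mu_s^2+x_0^2\ell .$$
By (3), this has border Waring rank at most $N+k+2$. The same bound holds for $f_W$. ∎

**Lemma 7.** There are a set $S\subseteq[N]$ and a diagonal matrix $\Lambda$ over $K$ with $h(W)\le\dim\ker(W[S]-\Lambda)$.

*Proof.* Let $H$ attain $h(W)$, and let $S=\{i:x_i|_H\ne0\}$. For $i\in S$, linear dependence gives a scalar $\lambda_i$ with $(Wx)_i=\lambda_ix_i$ on $H$. Vectors in $H$ are supported on $S$, so $H$ embeds in the kernel of $W[S]-\operatorname{diag}(\lambda_i)$. ∎

## 5. Constructing the matrix

We need a weighted blow-up of $G$ whose principal submatrices keep a small kernel however their diagonal is changed.

**Proposition 8.** Let $G$ be a graph on $[n]$, and put $\alpha=\alpha(G)$ and $N=n^5$. In deterministic polynomial time one can construct a rational symmetric $N\times N$ matrix $W$ such that

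(i) $W[I]=0$ for some $I$ with $|I|=N\alpha/n$;

(ii) $h(W)\le4N\sqrt{\alpha/n}$ in characteristic zero.

Over any field, one can sample in polynomial time a symmetric $0/1$ matrix that satisfies (i) always, and satisfies the bound in (ii) with probability $1-o(1)$ as $n\to\infty$.

### 5.1 Principal submatrices

Let $t=n^3$, and choose a prime $\pi$ with $2t<\pi\le4t$. For each edge $\{v<w\}$ put $s_{vw}=1$ and $s_{wv}=-1$. Put $s_{vw}=0$ for all other pairs. Define a skew-symmetric matrix $g$, indexed by $[n]\times[t]$, by
$$g_{(v,i),(w,j)}=s_{vw}\,\frac{\pi^{\,iw+jv}}{i+j}.$$
Its entries have polynomial bit length.

**Lemma 9.** For every $S\subseteq[n]\times[t]$ we have $\dim\ker g[S]\le t(\alpha+1)$.

*Proof.* Let $\nu$ be the largest number of nonzero entries of $g[S]$ lying in distinct rows and distinct columns. By Kőnig's theorem, some set of $\nu$ lines (rows or columns) covers all nonzero entries. Deleting their indices from $S$ leaves a set whose first coordinates are independent in $G$. So
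$$\nu\ge|S|-t\alpha .$$
It suffices to show that $\operatorname{rank}g[S]\ge\nu-n^3$.

Take a $\nu\times\nu$ submatrix of $g[S]$ whose nonzero entries contain a perfect matching. A nonzero entry has $\pi$-adic valuation $iw+jv$. By Egerváry's duality theorem for minimum-weight perfect matchings [6], there are integers $u_{v,i}$ for the rows and $u'_{w,j}$ for the columns such that

$$(iw-u_{v,i})+(jv-u'_{w,j})\ge0 \tag{4}$$

at every nonzero entry, with equality along some perfect matching.

Divide row $(v,i)$ by $\pi^{u_{v,i}}$ and column $(w,j)$ by $\pi^{u'_{w,j}}$, and reduce modulo $\pi$. This does not increase the rank. The resulting matrix $\bar g$ has entry $s_{vw}/(i+j)$ where (4) is an equality, and zero elsewhere.

Fix an ordered pair $(v,w)$ of adjacent vertices. The left side of (4) is a function of $i$ plus a function of $j$, and it is nonnegative on the whole $(v,w)$ block. Its zero set is therefore either empty or the product of the two sets of minimizers. Write it as $A_{vw}\times B_{vw}$, taking both factors empty in the first case.

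Suppose that rows $(v,i)$ and $(v,i')$ both lie in $A_{vw}\cap A_{vw'}$, where $w\ne w'$. Then
$$(i-i')w=u_{v,i}-u_{v,i'}=(i-i')w',$$
so $i=i'$. Hence at most $n\binom n2$ rows lie in more than one set $A_{vw}$. The same argument applies to the columns and the sets $B_{vw}$.

Delete all these rows and columns, at most $n^3$ in total. Apart from zero rows and columns, what remains of $\bar g$ is a direct sum of rectangular Cauchy matrices $\pm(1/(i+j))$. Since $\pi>2t$, the Cauchy determinant formula shows that each has full rank over $\mathbb F_\pi$. Each block therefore has rank at least the number of matching entries it contains. At least $\nu-n^3$ matching entries remain, which proves the claim. ∎

### 5.2 Arbitrary diagonals

**Lemma 10.** Let $Y,D$ be square matrices of size at most $N$ in characteristic zero. Suppose that $YD-DY=\mathrm{Id}+E$, where $\operatorname{rank}E\le\rho$ and $\rho>0$. Then $\dim\ker Y\le2\sqrt{N\rho}$.

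*Proof.* Let $k=\lceil\sqrt{N/\rho}\,\rceil$ and
$$Z=\{x\in\ker Y:\ ED^ix=0\text{ for }0\le i\le k-2\}.$$
Then $\dim Z\ge\dim\ker Y-(k-1)\rho$. Induction on $i$ gives $YD^ix=iD^{i-1}x$ for $x\in Z$ and $1\le i\le k-1$.

Suppose that $\sum_{i=0}^{l}D^ix_i=0$ with all $x_i\in Z$ and $l<k$. Applying $Y^l$ gives $l!\,x_l=0$. Hence the map $(x_0,\dots,x_{k-1})\mapsto\sum_iD^ix_i$ is injective on $Z^k$, and $k\dim Z\le N$. Therefore
$$\dim\ker Y\le N/k+(k-1)\rho\le2\sqrt{N\rho}. \qquad∎$$

*Proof of the deterministic part of Proposition 8.* Let $C$ be the $n\times n$ matrix with $C_{ab}=1/(a-b)$ for $a\ne b$ and zero diagonal. This is the Calogero–Moser matrix, and we use its standard commutation relation. Set
$$W=g\otimes C .$$
Both factors are skew-symmetric, so $W$ is symmetric. It is indexed by the $N=n^5$ triples $(v,i,a)$. The triples with $v$ in a maximum independent set give (i).

For (ii), fix a set $S$ and a diagonal matrix $\Lambda$, and put $M=W[S]-\Lambda$. Let $D$ be the diagonal matrix with entry $a$ at $(v,i,a)\in S$, and let $\mathbf J$ be the $n\times n$ all-ones matrix. Since $\Lambda$ commutes with $D$, comparing entries gives
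$$MD-DM=\Gamma-(g\otimes\mathbf J)[S],\qquad\text{where }\ \Gamma=(g\otimes\mathrm{Id})[S].$$

The matrix $g\otimes\mathbf J$ has rank at most $nt$. The matrix $\Gamma$ is block diagonal, with one principal submatrix of $g$ for each value of $a$. By Lemma 9, each block can be made invertible by adding a matrix of rank at most $t(\alpha+1)$. Let $\Gamma'$ be the resulting invertible matrix. It commutes with $D$, because $D$ is scalar on each block.

Thus $Y=\Gamma'^{-1}M$ satisfies $YD-DY=\mathrm{Id}+E$ with
$$\operatorname{rank}E\le nt(\alpha+1)+nt=N(\alpha+2)/n\le3N\alpha/n .$$
Lemma 10 gives $\dim\ker M\le2N\sqrt{3\alpha/n}$. Now (ii) follows from Lemma 7. ∎

### 5.3 Arbitrary fields

We use the zero-pattern bound of Rónyai, Babai and Ganapathy [16]. Over any field, $l$ polynomials of degree at most $d$ in $k$ variables have at most $\binom{ld+k}{k}$ zero patterns. Counting arguments of this kind are familiar from minrank lower bounds, for example [8].

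*Proof of the randomized part of Proposition 8.* Now let $t=n^4$, and index $W$ by $[n]\times[t]$. For each unordered pair $\{(v,i),(w,j)\}$ with $v,w$ adjacent, choose the corresponding symmetric pair of entries to be an independent uniform bit. Set all other entries to zero. Then (i) holds.

Suppose that some $M=W[S]-\Lambda$ has nullity at least $t(\alpha+1)$. Let $J\subseteq S$ index a basis of its rows, and put $I=S\setminus J$. Since $M$ is symmetric, $M[J]$ is invertible and

$$M[I]=W[I,J]\,M[J]^{-1}\,W[J,I]. \tag{5}$$

Call a vertex *heavy* if $I$ contains at least $n^3$ of its copies. The other vertices contribute fewer than $t$ elements to $I$. As $|I|\ge t(\alpha+1)$, there are more than $\alpha$ heavy vertices, so two of them are adjacent. Hence $W[I]$ contains at least $n^6$ independent random bits.

Fix disjoint sets $I,J$ with $|I|\ge t(\alpha+1)$, and condition on all entries outside $I\times I$. If (5) holds, the off-diagonal bits of $W[I]$ are determined by the zero pattern of
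$$W[I,J]\,\operatorname{adj}(M[J])\,W[J,I].$$
The entries of this matrix are at most $N^2$ polynomials, of degree at most $N$, in the at most $N$ diagonal entries of $\Lambda$. They have at most $(N^3+N)^N$ zero patterns.

Summing over $I$ and $J$, the probability that such an $M$ exists is at most
$$3^N(N^3+N)^N\,2^{-n^6}=2^{O(n^5\log n)-n^6}=o(1).$$
If none exists, Lemma 7 gives $h(W)<t(\alpha+1)\le2N\alpha/n$, which implies (ii). ∎

## 6. Proofs of Theorems 2 and 3

*Proof of Theorem 2.* Choose a sufficiently small $\delta>0$ such that $\gamma-\delta$ is rational and
$$2-4\sqrt\delta>c\,(2-\gamma+\delta).$$
Let $G$ be an instance of the corresponding independent set problem. By taking disjoint copies, we may assume that $n$ exceeds any given constant. Construct $W$ by Proposition 8, and put
$$r=\lceil(2-\gamma+\delta)N\rceil+2 .$$

If $\alpha(G)\ge(\gamma-\delta)n$, then Propositions 6 and 8(i) give $R(T_W)\le r$ and $\underline{WR}(f_W)\le r$.

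If $\alpha(G)\le\delta n$, then Propositions 6 and 8(ii) show that $\underline R(T_W)$ and $\underline{WR}(f_W)$ are both at least $(2-4\sqrt\delta)N$. For large $n$ this exceeds $cr$.

Over an arbitrary field, the same argument applies to $T_W$ with the random matrix $W$. ∎

*Proof of Theorem 3.* The hard instances above are rational tensors of cubical format, and $r$ is at most twice their side length. Identity testing for circuits with rational constants is in $\mathrm{coRP}\subseteq\mathrm{P/poly}$, with no restriction on the degree ([17]; see [7, §2]).

(a) As in [7], take $C_{N,r}$ as advice, substitute the input tensor $T$, and test whether $C_{N,r}(T,y)$ is identically zero. This decides the gap problem of Theorem 2(a) in $\mathrm{P/poly}$. A circuit whose specializations generate the ideal of $\sigma_r$ has both of the stated properties, which gives the last sentence of (a).

(b) We use the guess-and-verify argument of [3, 4]. Suppose the conclusion fails for some polynomial $s$. Given $(T,r)$, guess a circuit $C$ of size at most $s(N)$. Use two identity tests to check that $C(T)\ne0$ and that
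$$C\Big(\sum_{i=1}^r a_i\otimes b_i\otimes c_i\Big)=0$$
identically in the coordinates of the vectors $a_i,b_i,c_i$. Such a circuit exists if $\underline R(T)>cr$, and none exists if $R(T)\le r$. By Theorem 2(a), $\mathrm{coNP}\subseteq\mathrm{NP/poly}$. ∎

I do not know whether the factor $4/3$ is optimal, or whether the reduction in Theorem 2(a) can be made deterministic in positive characteristic.
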